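\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}

\title[Simple zeros of modular $L$-functions: a short proof]{A short proof that modular $L$-functions have many simple zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic newform of any weight, level, and character, and suppose that $L(s,f)$ satisfies the generalized Riemann hypothesis. Milinovich and Ng showed that $L(s,f)$ then has $\gg T(\log T)^{-\varepsilon}$ simple zeros up to height $T$. We give a short proof of the stronger bound $\gg T\log T$, so that a positive proportion of the zeros are simple. The proof is Montgomery's pair correlation argument with a sum over primes inserted into the kernel.
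\end{abstract}

\maketitle

\section{Introduction}

Let $H_k(q,\chi)$ be the set of normalized holomorphic cuspidal newforms of weight $k\ge1$, level $q\ge 1$, and character $\chi$. For $f\in H_k(q,\chi)$ and $\Re(s)>1$, write
\[
L(s,f)=\sum_{n=1}^\infty\frac{\lambda_f(n)}{n^s}
\qquad\text{and}\qquad
-\frac{L'}{L}(s,f)=\sum_{n=1}^\infty\frac{\Lambda_f(n)}{n^s},
\]
with the coefficients scaled so that the functional equation exchanges $s$ and $1-s$. The generalized Riemann hypothesis for $L(s,f)$, abbreviated $\mathrm{RH}_f$, says that every non-trivial zero has the form $\frac12+i\gamma$ with $\gamma$ real.

Up to height $T$ there are $N_f(T)\sim\frac{T}{\pi}\log T$ non-trivial zeros with positive ordinate, counted with multiplicity. Let $N_f^s(T)$ be the number of these that are simple. All of them are expected to be. Milinovich and Ng \cite[Theorem 1.1]{MN} proved that $\mathrm{RH}_f$ implies $N_f^s(T)\gg T(\log T)^{-\varepsilon}$ for each $\varepsilon>0$. We obtain their theorem in the following stronger form, by a much shorter argument.

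\begin{theorem}\label{main}
If $f\in H_k(q,\chi)$ satisfies $\mathrm{RH}_f$, then
\[
N_f^s(T)\gg T\log T
\]
for all sufficiently large $T$. The implied constant depends at most on $f$.
\end{theorem}

The proof needs only the explicit formula, Deligne's bound, and the Rankin--Selberg estimate for $|\lambda_f(p)|^2$ on average over primes.

\subsection{Earlier ways of counting simple zeros}

Conrey and Ghosh \cite{CG} showed unconditionally that the $L$-function of Ramanujan's $\Delta$ has infinitely many simple zeros, and Booker \cite{B} did the same for every newform. Quantitative versions are due to Booker, Milinovich, and Ng \cite{BMN}, de Faveri \cite{dF}, and Pearce-Crump \cite{PC}. The last of these gives $\Omega(T^{4/35-\varepsilon})$ simple zeros with $|\gamma|\le T$ at any level.

Under $\mathrm{RH}_f$, we know of no earlier improvement or second proof of the bound in \cite{MN}. That bound comes from comparing two moments of $L'(s,f)$ over the zeros. The second moment is bounded below using an approximate functional equation and an estimate for $\sum_{n\le x}|\lambda_f(n)|$ that depends on symmetric fourth powers. A higher moment is bounded above by Soundararajan's large deviation method. None of these steps occurs here.

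Our starting point is instead Montgomery's pair correlation method \cite{Mo}, which Rudnick and Sarnak \cite{RS} extended to automorphic $L$-functions. It produces simple zeros by showing that the average multiplicity of a zero is less than $2$. With the Fej\'er kernel it bounds this average by $4/3$ for $\zeta(s)$, but only by $13/6$ for $L(s,f)$. Optimizing the kernel does not bring the bound below $2$; see Gon\c{c}alves, de Laat, and Leijenhorst \cite{GLL}, who also record the problem of a positive proportion in degree two as open.

We get below $2$ by letting the kernel depend on the primes. Weighting the zeros by a Dirichlet polynomial is an idea of Montgomery and Odlyzko \cite{MO}, and two recent papers on $\zeta(s)$ are close to ours in spirit. Inoue \cite{In} combines such a weight with pair correlation to find small gaps between zeros. Xu \cite{Xu} applies Montgomery's inequality one zero at a time, together with a mollified derivative and fourth moments of short Dirichlet polynomials, to count simple zeros.

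\subsection{Auxiliary propositions}

For large $T$, set
\[
X=\frac{T}{\log^2T},\qquad \LL=\log X,\qquad \theta_n=\frac{\log n}{\LL},\qquad c(n)=\frac{\Lambda_f(n)}{\LL\sqrt n}.
\]
Define a sequence supported on $1$ and the primes $p\le X$ by
\[
r(1)=1,\qquad r(p)=2(1-\theta_p)\,c(p).
\]
Our kernel is
\begin{equation}\label{kernel}
K(t,t')=\int_0^1\Big(\sum_{n\le X^x}r(n)n^{-it}\Big)X^{ix(t-t')}\,dx .
\end{equation}
We compare the two functions
\[
B(t)=K(t,t)=\sum_{n\le X}(1-\theta_n)r(n)n^{-it}
\qquad\text{and}\qquad
S(t)=\sum_{\gamma'}|K(t,\gamma')|^2,
\]
where $\gamma'$ runs over the ordinates of all the non-trivial zeros, with multiplicity. To average over the zeros, let $I=[T/4,T]$ and $H=T/\log T$, and put
\[
w(t)=\frac{1}{\sqrt\pi H}\int_{T/2}^{3T/4}e^{-(t-\tau)^2/H^2}\,d\tau,
\qquad
\M[F]=\frac{8\pi}{T\LL}\sum_{\gamma\in I}w(\gamma)F(\gamma).
\]
Note that $0\le w\le1$ on the real line.

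\begin{proposition}\label{second}
Assume $\mathrm{RH}_f$. As $T\to\infty$,
\[
\M\big[|B|^2\big]=\frac{29}{15}+o(1)
\qquad\text{and}\qquad
\M[S]=\frac{1216}{315}+o(1).
\]
\end{proposition}

\begin{proposition}\label{fourth}
Assume $\mathrm{RH}_f$. Then $\M\big[|B|^4\big]\ll1$.
\end{proposition}

\subsection{The proof of Theorem \ref{main}}

The theorem follows at once from these two propositions.

\begin{proof}[Proof of Theorem \ref{main}]
If $\frac12+i\gamma$ is a zero of multiplicity $m$, then the terms $\gamma'=\gamma$ show that $S(\gamma)\ge m|B(\gamma)|^2$. Let $\mathbf 1_s(\gamma)$ be $1$ if $m=1$ and $0$ otherwise. At every zero we then have
\[
\mathbf 1_s(\gamma)|B(\gamma)|^2\ge 2|B(\gamma)|^2-S(\gamma).
\]
Averaging this inequality and using Proposition \ref{second} gives
\[
\M\big[\mathbf 1_s|B|^2\big]\ge\frac{58}{15}-\frac{1216}{315}+o(1)=\frac{2}{315}+o(1).
\]
By the Cauchy--Schwarz inequality and Proposition \ref{fourth},
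\[
1\ll\M[\mathbf 1_s]\,\M\big[|B|^4\big]\ll\M[\mathbf 1_s]\le\frac{8\pi}{T\LL}N_f^s(T).
\]
Since $\LL\sim\log T$, the theorem is proved.
\end{proof}

\noindent{\sc Remarks.}

\smallskip

\noindent{\it 1.} If the terms $r(p)$ are deleted, $|K|^2$ becomes the Fej\'er kernel. The constants in Proposition \ref{second} are then $2$ and $13/3$, whose ratio is the $13/6$ mentioned above. The reason for including the primes is that, by the explicit formula, zeros are sparse where sums such as $\Re\sum c(p)p^{-it}$ are positive. Our kernel therefore favors zeros with few neighbors, and less is lost in discarding the terms $\gamma'\ne\gamma$. The factor $2(1-\theta_p)$ was chosen to make the integrals easy and has not been optimized.

\smallskip

\noindent{\it 2.} The shape of the weight was suggested by \cite{MN}. With $\lambda_f(n)/\sqrt n$ in place of $r(n)$, the function $B$ would be essentially a combination of the two Dirichlet polynomials in their approximate functional equation for $L'(s,f)$. Keeping only the primes is what makes the fourth moment bounded.

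\subsection{Conventions and notation}

Implied constants, and the rates at which $o(1)$ terms tend to zero as $T\to\infty$, depend only on $f$. The letters $p$ and $p'$ denote primes, $\Lambda$ is von Mangoldt's function, and $x_+=\max(x,0)$. All sequences, including Dirichlet convolutions $a*b$, are restricted to $1\le n\le X$. We write
\[
D_a(t)=\sum_{n\le X}a(n)n^{-it},\qquad
\langle a,b\rangle=\sum_{n\le X}a(n)\overline{b(n)},\qquad
\|a\|^2=\langle a,a\rangle .
\]

\subsection{Organization of the article}

The standard results that we quote are stated in \S2. In \S3 we apply the explicit formula twice, and in \S4 we evaluate the sums over primes that result. The two propositions are deduced in \S5.

\section{Properties of modular $L$-functions}

The Ramanujan bound (Deligne \cite{D}; see \cite{DS} for $k=1$ and \cite{Li} for $p\mid q$) gives
\begin{equation}\label{deligne}
|\Lambda_f(n)|\le2\Lambda(n)\qquad(n\ge1).
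\end{equation}
The simple pole of the Rankin--Selberg convolution of $f$ and $\bar f$ gives
\begin{equation}\label{rankin}
\sum_{p\le y}\frac{|\Lambda_f(p)|^2}{p}\sim\frac12\log^2y\qquad(y\to\infty);
\end{equation}
see \cite[Proposition 2.3]{RS}. Any interval $[t,t+1]$ contains $O(\log(|t|+2))$ ordinates $\gamma$ \cite[Proposition 5.7]{IK}.

We use the Guinand--Weil explicit formula in the following form (see \cite[\S5.5]{IK}). Let $h$ be an entire function such that $z^2h(z)$ is bounded for $|\Im(z)|\le1$, and let $\widehat h(u)=\int_{\mathbb R}h(t)e^{-itu}\,dt$. Then
\begin{equation}\label{explicit}
2\pi\sum_\gamma h(\gamma)=\int_{\mathbb R}h(t)\Omega(t)\,dt
-\sum_{d=1}^\infty\frac{\Lambda_f(d)\,\widehat h(\log d)+\overline{\Lambda_f(d)}\,\widehat h(-\log d)}{\sqrt d},
\end{equation}
where, by Stirling's formula,
\begin{equation}\label{omega}
\Omega(t):=\log\frac{q}{4\pi^2}+2\Re\frac{\Gamma'}{\Gamma}\Big(\frac k2+it\Big)=2\log(|t|+2)+O(1).
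\end{equation}
In particular $\Omega(t)=2\LL+O(\log\LL)$ for $T/8\le t\le2T$.

\section{Some estimates for sums over zeros}

The first lemma will evaluate the sum over $\gamma'$ that defines $S(t)$.

\begin{lemma}\label{local}
Assume $\mathrm{RH}_f$. Let $\phi:\mathbb R\to\mathbb C$ be a step function that vanishes outside $[0,1]$ and has total variation at most $\sqrt T$. Put $\Phi(v)=\int_0^1\phi(x)X^{ixv}\,dx$. Then, uniformly in $\phi$ and in $t\in I$,
\begin{align*}
\sum_\gamma|\Phi(t-\gamma)|^2&=(2+o(1))\int_0^1|\phi(x)|^2\,dx\\
&\qquad-2\Re\sum_{n\le X}c(n)n^{-it}\int_{\theta_n}^1\phi(x-\theta_n)\overline{\phi(x)}\,dx+o(1).
\end{align*}
\end{lemma}

\begin{proof}
Integration by parts gives $|\Phi(v)|\le\sqrt T\,X^{|\Im(v)|}/(\LL|v|)$. Hence \eqref{explicit} applies to
\[
h(z)=\Phi(t-z)\overline{\Phi(t-\bar z)}=\iint\phi(y)\overline{\phi(x)}\,X^{i(x-y)(z-t)}\,dy\,dx,
\]
which equals $|\Phi(t-z)|^2$ for real $z$. Substituting $y=x-u/\LL$ and using Fourier inversion, we find that
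\[
\widehat h(u)=\frac{2\pi}{\LL}\,e^{-itu}\int\phi(x-u/\LL)\overline{\phi(x)}\,dx .
\]
This vanishes for $|u|\ge\LL$, and $\widehat h(-u)$ is the conjugate of $\widehat h(u)$. So the sum over $d$ in \eqref{explicit}, divided by $2\pi$, yields the sum over $n$ in the lemma. For the integral in \eqref{explicit}, we treat $|\tau-t|\le T/8$ and $|\tau-t|>T/8$ separately. By \eqref{omega},
\[
\int_{\mathbb R}h(\tau)\,|\Omega(\tau)-2\LL|\,d\tau
\ll\widehat h(0)\log\LL+\frac{T}{\LL^2}\int_{T/8}^\infty\frac{\log v}{v^2}\,dv
\ll\widehat h(0)\log\LL+\frac1\LL .
\]
Since $\widehat h(0)=\frac{2\pi}{\LL}\int|\phi|^2$, it follows that $\frac1{2\pi}\int h\Omega=(2+o(1))\int|\phi|^2+o(1)$.
\end{proof}

The second lemma will evaluate the average over $\gamma$. It is a smoothed form of the Landau--Gonek formula \cite{Go}. Its main term also appears in \cite[Proposition 4.1]{MN}, where the cutoff is sharp and the error terms take much more work.

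\begin{lemma}\label{mean}
Assume $\mathrm{RH}_f$. Uniformly for all sequences $a$ and $b$,
\[
\M\big[D_a\overline{D_b}\big]=2\langle a,b\rangle-\langle c*a,b\rangle-\langle a,c*b\rangle+o\big(\|a\|\,\|b\|\big).
\]
\end{lemma}

\begin{proof}
We first record the decay of $w$ and $\widehat w$. A real $t\notin I$ lies at distance at least $(|t|+T)/8$ from $[T/2,3T/4]$, so
\begin{equation}\label{wdecay}
w(t)\le e^{-(|t|+T)^2/(64H^2)}\ll(|t|+T)^{-10}\qquad(t\notin I).
\end{equation}
Also $\widehat w(0)=T/4$ and $|\widehat w(u)|\le Te^{-H^2u^2/4}$. Let $l\ne n$ be positive integers with $n\le X$. Then $|\log(l/n)|\ge1/(2X)$, and $|\log(l/n)|\ge\frac12\log l$ if $l>X^2$. As $H/X=\log T$, we obtain
\begin{equation}\label{whatdecay}
\widehat w\big(\pm\log(l/n)\big)\ll(lT)^{-10}.
\end{equation}

We may suppose that $\|a\|=\|b\|=1$, so that $\sum_{m,n}|a(m)b(n)|\le X$. Apply \eqref{explicit} with
\[
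h(z)=w(z)\sum_{m,n\le X}a(m)\overline{b(n)}\Big(\frac nm\Big)^{iz},
\qquad
\widehat h(u)=\sum_{m,n\le X}a(m)\overline{b(n)}\,\widehat w\Big(u+\log\frac mn\Big).
\]
By \eqref{wdecay}, the left side of \eqref{explicit} is $\frac14T\LL\,\M[D_a\overline{D_b}]+O(1)$. By \eqref{whatdecay}, we may keep only the terms $dm=n$ in $\widehat h(\log d)$ and only the terms $dn=m$ in $\widehat h(-\log d)$. The sum over $d$ is therefore
\[
\tfrac14T\LL\big(\langle c*a,b\rangle+\langle a,c*b\rangle\big)+O(1).
\]
In the same way, $\int wD_a\overline{D_b}=\widehat h(0)=\frac14T\langle a,b\rangle+O(1)$. In particular $\int w|D_a|^2$ and $\int w|D_b|^2$ are $O(T)$, so $\int|h|\ll T$. Now \eqref{omega} and \eqref{wdecay} give
\[
\int_{\mathbb R}h(t)\Omega(t)\,dt=\tfrac14T\LL\cdot2\langle a,b\rangle+O(T\log\LL).
\]
Dividing by $\frac14T\LL$ proves the lemma.
\end{proof}

\section{Averages of the coefficients $\Lambda_f(n)$}

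\begin{lemma}\label{conv}
Every sequence $a$ satisfies $\big\|\,|c|*|a|\,\big\|\ll\|a\|$. In particular, the norms of $c$, $r$, $c*r$, and $|c|*|c|$ are $O(1)$.
\end{lemma}

\begin{proof}
For $n\le X$ we have $\sum_{d\mid n}\Lambda(d)=\log n\le\LL$. So \eqref{deligne} and the Cauchy--Schwarz inequality give
\[
\Big(\sum_{dm=n}|c(d)a(m)|\Big)^2\le\frac4\LL\sum_{dm=n}\frac{\Lambda(d)}{d}|a(m)|^2 .
\]
Sum over $n\le X$ and use $\sum_{d\le X}\Lambda(d)/d\ll\LL$. Taking $a$ to be supported at $1$ shows that $\|c\|\ll1$, and the remaining bounds follow.
\end{proof}

The constants in Proposition \ref{second} come from the next lemma.

\begin{lemma}\label{constants}
Let $b(n)=(1-\theta_n)r(n)$ and $g=c*r$. Then
\begin{equation}\label{sum1}
2\|b\|^2-2\Re\langle c*b,b\rangle=\frac{29}{15}+o(1)
\end{equation}
and
\begin{equation}\label{sum2}
\sum_{n\le X}(1-\theta_n)\Big(4|r(n)|^2-8\Re\big(g(n)\overline{r(n)}\big)+2|g(n)|^2\Big)=\frac{1216}{315}+o(1).
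\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be the measure on $[0,1]$ with mass $|c(p)|^2$ at $\theta_p$ for each $p\le X$. By \eqref{rankin}, $\nu([0,x])\to x^2/2$ for each $x\in[0,1]$. Thus $\nu$ converges weakly to $x\,dx$, and $\nu\times\nu$ converges weakly to $xy\,dx\,dy$. We also use $\int_0^1x(1-x)^j\,dx=\frac1{(j+1)(j+2)}$.

The sequence $b$ is supported on $1$ and the primes, with $b(1)=1$ and $b(p)=2(1-\theta_p)^2c(p)$. Moreover $(c*b)(1)=0$ and $(c*b)(p)=c(p)$. Hence the left side of \eqref{sum1} tends to
\[
2+\int_0^1\big(8(1-x)^4-4(1-x)^2\big)\,x\,dx=2+\frac{8}{30}-\frac4{12}=\frac{29}{15}.
\]

In \eqref{sum2}, the term $n=1$ equals $4$, because $g(1)=0$. Since $g(p)=c(p)$, the contribution of the primes tends to
\[
\int_0^1\big(16(1-x)^3-16(1-x)^2+2(1-x)\big)\,x\,dx=\frac{16}{20}-\frac{16}{12}+\frac26=-\frac15 .
\]
If $n=pp'$ with $p\neq p'$, then $r(n)=0$ and $g(n)=2(2-\theta_p-\theta_{p'})c(p)c(p')$. Each such $n$ arises from two ordered pairs $(p,p')$, and the diagonal has $\nu\times\nu$-measure $\sum_p|c(p)|^4\ll\LL^{-4}$. So the contribution of these $n$ tends to
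\begin{align*}
4\int_0^1\!\!\int_0^1(1-x-y)_+(2-x-y)^2\,xy\,dx\,dy
&=4\int_0^1(1-u)(2-u)^2\,\frac{u^3}{6}\,du\\
&=\frac23\Big(1-\frac85+\frac56-\frac17\Big)=\frac{19}{315}.
\end{align*}
For every other $n$ we have $r(n)=0$, and $g(n)=\sum_{dm=n}c(d)r(m)$ has at most two non-zero terms. In each of them, either $d=p^j$ with $j\ge2$, or $d=m=p$. By \eqref{deligne}, these $n$ contribute
\[
\ll\|r\|^2\sum_p\sum_{j\ge2}|c(p^j)|^2+\sum_p|c(p)|^4\ll\LL^{-2}.
\]
Finally, $4-\frac15+\frac{19}{315}=\frac{1216}{315}$.
\end{proof}

\section{Proofs of Propositions \ref{second} and \ref{fourth}}

Lemmas \ref{mean} and \ref{conv} show that
\begin{equation}\label{upper}
\M\big[|D_a|^2\big]\ll\|a\|^2
\end{equation}
for every sequence $a$. In particular $\M[1]\ll1$.

\begin{proof}[Proof of Proposition \ref{second}]
Let $b$ and $g$ be as in Lemma \ref{constants}. Since $B=D_b$, the first assertion follows from Lemma \ref{mean} and \eqref{sum1}.

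For the second, let $a_x$ denote the restriction of a sequence $a$ to $n\le X^x$. Fix $t\in I$ and take $\phi(x)=D_{r_x}(t)$ for $0\le x\le1$ in Lemma \ref{local}. This is allowed, because the total variation of $\phi$ is at most $2\sum|r(n)|\ll\sqrt X=o(\sqrt T)$. By \eqref{kernel} we have $\Phi(t-t')=K(t,t')$. Also
\[
\sum_{n\le X^x}c(n)n^{-it}\phi(x-\theta_n)=\sum_{nm\le X^x}c(n)r(m)(nm)^{-it}=D_{g_x}(t).
\]
Therefore, uniformly for $t\in I$,
\begin{equation}\label{Sformula}
S(t)=(2+o(1))\int_0^1|D_{r_x}(t)|^2\,dx-2\Re\int_0^1D_{g_x}(t)\overline{D_{r_x}(t)}\,dx+o(1).
\end{equation}

The sequences $r_x$ and $g_x$ have bounded norm, and $c*a_x$ agrees with $c*a$ for $n\le X^x$. So Lemma \ref{mean} gives, uniformly in $x$,
\begin{align*}
\M\big[|D_{r_x}|^2\big]&=\sum_{n\le X^x}\Big(2|r(n)|^2-2\Re\big(g(n)\overline{r(n)}\big)\Big)+o(1),\\
\M\big[D_{g_x}\overline{D_{r_x}}\big]&=\sum_{n\le X^x}\Big(2g(n)\overline{r(n)}-(c*g)(n)\overline{r(n)}-|g(n)|^2\Big)+o(1).
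\end{align*}
Here $(c*g)(n)\overline{r(n)}=0$ for all $n$, since $c*g=c*c*r$ vanishes at $1$ and at the primes. Now apply $\M$ to \eqref{Sformula}. The error terms contribute $o(1)$ by \eqref{upper}, and integration over $x$ attaches the factor $1-\theta_n$ to the $n$th term. Thus $\M[S]$ equals the left side of \eqref{sum2} up to $o(1)$, as required.
\end{proof}

The polynomial $B^2$ is too long for \eqref{upper}. We get around this with an idea that goes back to Selberg \cite{Se}: on the Riemann hypothesis, the positivity of a sum over zeros lets one control a long sum over primes by a shorter one.

\begin{proof}[Proof of Proposition \ref{fourth}]
For $0\le y\le1$, let
\[
P_y(t)=\sum_{n\le X}(y-\theta_n)_+\,c(n)n^{-it}.
\]
We have $4\int_0^1(y-\theta_n)_+\,dy=2(1-\theta_n)^2$. By \eqref{deligne}, the sum of $|c(p^j)|$ over $p^j\le X$ with $j\ge2$ is $\ll\LL^{-1}\sum_{p\le X}(\log p)/p\ll1$. Hence
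\[
B(t)=4\int_0^1P_y(t)\,dy+O(1).
\]
By H\"older's inequality, it is enough to show that $\M[|P_{2y}|^4]\ll1$ uniformly for $0\le y\le\frac12$.

Fix such a $y$ and a complex number $\omega$ with $|\omega|=1$. Let $\phi$ equal $1$ on $[0,y]$, $\bar\omega$ on $(y,2y]$, and $0$ elsewhere. For $\theta\ge0$,
\[
\int\phi(x-\theta)\overline{\phi(x)}\,dx=2(y-\theta)_++\omega\big((2y-\theta)_+-2(y-\theta)_+\big).
\]
The sum over zeros in Lemma \ref{local} is non-negative. So, uniformly in $\omega$, $y$, and $t\in I$,
\[
\Re\Big(2P_y(t)+\omega\big(P_{2y}(t)-2P_y(t)\big)\Big)\le2y+o(1).
\]
Choosing $\omega$ so that $\omega P_{2y}(t)=|P_{2y}(t)|$, we deduce for large $T$ that
\[
|P_{2y}(t)|\le4|P_y(t)|+2\qquad(t\in I).
\]
Since $y\le\frac12$, the polynomial $P_y^2$ has length at most $X$, and its coefficients are bounded in absolute value by $|c|*|c|$. Lemma \ref{conv} and \eqref{upper} now give $\M[|P_y|^4]\ll1$, and therefore $\M[|P_{2y}|^4]\ll1$.
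\end{proof}

\end{document}
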